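\documentclass{amsart}
\usepackage{amssymb}
\usepackage[headings]{fullpage}
\usepackage[colorlinks]{hyperref}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Cp}{\CC_p}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Fbar}{\overline{\mathbb F}_p}
\newcommand{\OO}{\mathcal O}
\newcommand{\Eb}{\breve E}
\newcommand{\Et}{\tilde{\mathbb E}}
\newcommand{\Bt}{\tilde{\mathbb B}}
\newcommand{\vp}{\varphi}
\newcommand{\Dcris}{\mathbb D_{\mathrm{cris}}}
\newcommand{\Lalg}{L^{\mathrm{alg}}}
\newcommand{\bG}{\mathbf G}
\newcommand{\bt}{\mathbf t}
\newcommand{\bx}{\mathbf x}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ad}{ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
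\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Wach Modules and Algebraic Relations between Twisted Modular $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the algebraic relations between the central $L$-values of weight two modular forms in a cyclotomic tower. Let $f_1,\dots,f_r$ be newforms of weight two and level prime to an odd prime $p$, each ordinary or supersingular at $p$. We show that a polynomial over the Iwasawa algebra which vanishes at the normalized twisted values for infinitely many characters must vanish on a whole arithmetic progression of layers, and that such relations come from explicit multiplicative and linear ones. Under an independence condition on the Hecke eigenvalues at $p$, we deduce that a nonzero complex polynomial vanishes at $(L(f_1,\chi,1),\dots,L(f_r,\chi,1))$ for only finitely many $\chi$ of $p$-power conductor. We also prove that supersingular $p$-adic $L$-functions with different local types are algebraically independent over the Iwasawa algebra. The proofs use Wach modules to express supersingular Mazur--Tate elements in terms of Hodge--Tate periods.
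\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $f=\sum a_nq^n$ be a newform of weight two, level $N$ and character $\psi$, and let $p\nmid N$ be an odd prime. Rohrlich \cite{Roh} proved that $L(f,\chi,1)\neq0$ for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor. His method is to average over the Galois conjugates of $\chi$. Averages also detect linear relations between the values attached to different forms; for instance, Luo and Ramakrishnan \cite{LR} used them to show that a newform is determined by its twisted central values. To treat a relation of degree $d$ in this way, one would have to evaluate a moment of order $d$. Second moments are already difficult (see \cite{BFKMMS}), and to our knowledge no asymptotic formula is available in these families for $d\geq3$.

Iwasawa theory describes the same values $p$-adically. If $f$ is ordinary at $p$, they are interpolated by a bounded power series \cite{MTT}. If $f$ is supersingular at $p$, meaning that $a_p$ is not a $p$-adic unit, the interpolating series are unbounded. They were decomposed in terms of two bounded series by Pollack \cite{Pol} for $a_p=0$, and by Sprung \cite{Spr} and Lei, Loeffler and Zerbes \cite{LLZ} in general. In \cite[\S5.4]{LLZ}, the matrices in Sprung's decomposition are identified with Frobenius matrices on a Wach module.

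Most later work concerns one form at a time. The valuations of the twisted values were studied by Perrin-Riou \cite{PR}, Kurihara \cite{Kur}, Pollack and Sprung. For recent progress on the main conjecture, see Castella, Liu and Wan \cite{CLW}. The conjectures on the vanishing of analytic $\mu$-invariants have been proved for a given elliptic curve and all large $p$ by Geng and Zhai \cite{GZ}, and for $p\le3$ by He and Yan \cite{HY}.

\subsection{Statement of the main results}

We consider several forms at once. Which polynomial relations can their twisted values satisfy infinitely often? How independent are the unbounded factors in their $p$-adic $L$-functions?

Let $f_1,\dots,f_r$ be newforms of weight two, with levels $N_i$ prime to $p$ and characters $\psi_i$. Let $\alpha_i,\beta_i$ be the roots of $X^2-a_p(f_i)X+\psi_i(p)p$, where $\alpha_i$ is the unit root if $f_i$ is ordinary. Fix characters $\eta_i$ modulo $p$. For a nontrivial character $\xi$ of $1+p\Zp$ of order $p^n$, let $\bx(\xi)\in\Qbar^r$ be the vector of algebraic parts $\Lalg(f_i,\eta_i\xi)$ of the twisted central values (see \eqref{birch}). We call $n$ the \emph{level} of $\xi$. Let $\Lambda_E$ be the Iwasawa algebra of $1+p\Zp$ over a sufficiently large finite extension $E$ of $\Qp$, and let $K$ be its field of fractions.

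Our first result is an analogue of the Skolem--Mahler--Lech theorem. It needs no further hypothesis on the forms.

\begin{theorem}[see Theorem~\ref{main}]\label{introA}
There are an explicit integer $m\geq1$ and explicit irreducible subvarieties $Z_0,\dots,Z_{m-1}$ of $\mathbb A^r_K$ with the following property. Let $P\in\Lambda_E[T_1,\dots,T_r]$, and let $\xi$ run over the nontrivial characters of level congruent to $c$ modulo $m$.
\begin{itemize}
\item[(i)] If $P$ vanishes on $Z_c$, then $P(\xi;\bx(\xi))=0$ for all these $\xi$.
\item[(ii)] Otherwise, $P(\xi;\bx(\xi))=0$ for only finitely many of them.
\end{itemize}
Each $Z_c$ is the product of the closure of a translate of a subtorus, coming from the ordinary forms, and of a line or a plane for each value of $a_p(f_i)^2/\psi_i(p)$ taken by the supersingular forms.
\end{theorem}

To rule out relations altogether, we use the following assumptions.
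\begin{itemize}
\item \textbf{Assumption (A)}: the ratios $\alpha_i/\beta_i$ of the ordinary $f_i$ are multiplicatively independent.
\item \textbf{Assumption (B)}: the numbers $a_p(f_i)^2/\psi_i(p)$ of the supersingular $f_i$ are distinct.
\end{itemize}

\begin{theorem}[see Theorem~\ref{complex}]\label{introB}
Suppose that (A) and (B) hold, and let $0\neq P\in\CC[T_1,\dots,T_r]$. Then
\[P\big(L(f_1,\chi,1),\dots,L(f_r,\chi,1)\big)\neq0\]
for all but finitely many primitive Dirichlet characters $\chi$ of $p$-power conductor.
\end{theorem}

Rohrlich's theorem, which we use in the proof, is the case $r=1$, $P=T_1$. The assumptions hold for any number of elliptic curves over $\QQ$ whose reductions at $p$ are good and pairwise non-isogenous over $\Fbar$ (Corollary~\ref{curves}). In the supersingular case we also obtain a result on the $p$-adic $L$-functions themselves.

\begin{theorem}[see Theorem~\ref{padic}]
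Suppose that all the $f_i$ are supersingular at $p$. Under (B), the $r$ functions $L_{p,\alpha_i}(f_i,\eta_i)$ are algebraically independent over $K$. If the ratios $\alpha_i/\beta_i$ are multiplicatively independent, then the $2r$ functions $L_{p,\alpha_i}(f_i,\eta_i)$, $L_{p,\beta_i}(f_i,\eta_i)$ are algebraically independent over $K$.
\end{theorem}

The main work is in the supersingular case. The Mazur--Tate elements and the Frobenius iterates of a vector in the Wach module satisfy the same recurrence. This expresses a twisted value as a linear combination of two Hodge--Tate periods, which do not depend on $n$, with coefficients obtained by specializing fixed Witt vectors at level $n$. We show that such specializations are asymptotically linearly disjoint from $\Cp$ (Proposition~\ref{disjoint}), and that the periods are algebraically independent (Proposition~\ref{periods}).

These are results in characteristic zero. They do not settle the vanishing of $\mu$-invariants at a given $p\geq5$, and they do not cover higher weights. When (A) or (B) fails, we do not decide whether a relation with constant coefficients can hold infinitely often.

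\subsection{Notation}

We regard $\Qbar$ as a subfield of both $\CC$ and $\Cp$, and normalize the valuation $v$ of $\Cp$ by $v(p)=1$. The field $E\subset\Cp$ is a finite extension of $\Qp$, enlarged when necessary, with ring of integers $\OO$ and uniformizer $\varpi$. We write $G_E\supset I_E$ for its absolute Galois group and inertia group, and $\Eb\subset\Cp$ for the completion of its maximal unramified extension.

Put $\Lambda=\OO[[X]]$, $\Lambda_E=\Lambda[1/p]$, $\omega_n=(1+X)^{p^n}-1$ and $\Phi_n=\omega_n/\omega_{n-1}$. Let $\gamma=1+p$. For $x\in\Zp^\times$, define $\ell(x)\in\Zp$ by requiring $x\gamma^{-\ell(x)}$ to be a root of unity. The letter $\xi$ always denotes a character of $1+p\Zp$ of order $p^n$ with $n\geq1$, extended to $\Zp^\times$ trivially on the roots of unity. For a power series $F$ we put $F(\xi)=F(\xi(\gamma)-1)$. If $P$ is a polynomial over $\Lambda_E$, then $P(\xi;\,\cdot\,)$ is obtained by evaluating its coefficients at $\xi$.

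\section{Wach modules and Hodge--Tate periods}

In this section we fix a generator $\varepsilon=(\varepsilon^{(n)})$ of $\Zp(1)$. All the results hold for every such choice.

\subsection{Specialization maps}

Let $\Et^+=\varprojlim_{x\mapsto x^p}\OO_{\Cp}$, with elements written $x=(x^{(n)})$, and let $\Et$ be its fraction field. Put $\Bt^+=W(\Et^+)[1/p]$ and $\Bt=W(\Et)[1/p]$. Let $\vp$ be the Frobenius, $\theta:\Bt^+\to\Cp$ Fontaine's map, and $\pi=[\varepsilon]-1$. We extend $\vp$ and the Galois action $E$-linearly to $R=E\otimes_{\Qp}\Bt^+$, and map $\Lambda_E$ to $R$ by $X\mapsto\pi$. For $n\geq0$, define a ring homomorphism
\[\iota_n:R\longrightarrow\Cp,\qquad u\otimes b\longmapsto u\,\theta(\vp^{-n}b).\]
Then $\iota_n(F(\pi))=F(\varepsilon^{(n)}-1)$ for $F\in\Lambda_E$.

Let $E_0$ be the maximal unramified subfield of $E$, and $h=[E_0:\Qp]$. We use $\theta$ to identify $W(\Fbar)[1/p]\subset\Bt^+$ with $\breve{\QQ}_p$. Then
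\[R=\prod_{c\in\ZZ/h\ZZ}R_c,\qquad R_c=E\otimes_{E_0,\vp^c}\Bt^+,\]
and $\iota_n$ factors through $R_c$ when $n\equiv c\bmod h$.

\begin{lemma}\label{limit}
Let $0\neq b\in R_c$. As $n\to\infty$ with $n\equiv c\bmod h$, the valuation $v(\iota_n(b))$ converges to an element of $v(E^\times)$. The ring $R_c$ is a domain, and $\Lambda_E\to R_c$ is injective.
\end{lemma}

\begin{proof}
Take the Teichm\"uller expansion $b=\sum_{k\geq k_0}\varpi^k[x_k]$, with $x_k\in\Et^+$ and $x_{k_0}\neq0$. Then $\iota_n(b)=\sum\varpi^kx_k^{(n)}$. Since $v(x_{k_0}^{(n)})=p^{-n}v(x_{k_0}^{(0)})$ tends to $0$, the first term dominates for large $n$, and the limit is $k_0v(\varpi)$. In particular, a product of two nonzero elements has nonzero image under $\iota_n$ for large $n$. The last assertion holds because a nonzero element of $\Lambda_E$ has finitely many zeros in the open unit disc.
\end{proof}

\begin{proposition}\label{disjoint}
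Let $n$ run through a sequence of integers congruent to $c$ modulo $h$ which tends to infinity and converges in $\hat\ZZ$. Let $t_1,\dots,t_k\in\Cp$ be linearly independent over $\Eb$, and let $b_1,\dots,b_k\in R_c$ be not all zero. Then $v\big(\sum_it_i\,\iota_n(b_i)\big)$ converges to a finite limit.
\end{proposition}

\begin{proof}
The field $\Eb$ is complete and discretely valued, so the $\Eb$-span of the $t_i$ has an orthogonal basis $d_1,\dots,d_k$ \cite[\S2.4]{BGR}. The numbers $v(d_l)$ are distinct modulo $v(E^\times)$. Indeed, $\Eb$ and $\Cp$ have the same residue field, so if $v(d_l)\equiv v(d_{l'})$ with $l\neq l'$, there would be $u\in\Eb$ with $v(d_l-ud_{l'})>v(d_l)$. This contradicts orthogonality. Write $t_i=\sum_lm_{il}d_l$ with $(m_{il})\in\GL_k(\Eb)$.

Let $\nu\in\hat\ZZ$ be the limit of the sequence. Then $\vp^\nu$ is an automorphism of $W(\Fbar)$, and we have a ring homomorphism
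\[j:\Eb=E\otimes_{E_0}\breve{\QQ}_p\longrightarrow R_c,\qquad u\otimes w\longmapsto u\otimes\vp^\nu(w).\]
Modulo any power of $p$, each $w\in W(\Fbar)$ has a finite Frobenius orbit. Hence $\iota_n(j(x))\to x$ for every $x\in\Eb$.

Put $b_l'=\sum_ij(m_{il})b_i$. These elements are not all zero. Since the $\iota_n(b_i)$ are bounded,
\[\sum_it_i\,\iota_n(b_i)-\sum_ld_l\,\iota_n(b_l')\longrightarrow0.\]
By Lemma~\ref{limit}, the valuations of the terms $d_l\,\iota_n(b'_l)$ with $b'_l\neq0$ converge to finite limits, and these limits are distinct. The valuation of either sum therefore converges to the least of them.
\end{proof}

\subsection{The representations \texorpdfstring{$V_a$}{Va}}

Let $a\in\varpi\OO$. Let $V_a$ be the two-dimensional crystalline $E$-linear representation of $G_{\Qp}$ such that $\Dcris(V_a)$ has a basis $\nu_1,\nu_2$ with
\[\vp(\nu_1)=p\nu_2,\qquad\vp(\nu_2)=-\nu_1+a\nu_2,\]
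and has filtration jumps $0$ and $1$, with $\operatorname{Fil}^1=E\nu_1$. Its Hodge--Tate weights are $0$ and $-1$. It is absolutely irreducible, because both eigenvalues of $\vp$ have valuation strictly between $0$ and $1$.

We need the following facts about its Wach module $\NN(V_a)$, for which see \cite[\S II.1]{Ber04} and \cite[\S3]{BLZ} with $k=2$; they are also recalled in \cite[\S\S2.2 and 5.4]{LLZ}.
\begin{enumerate}
\item $\NN(V_a)$ is a Galois-stable free module over $E\otimes\Zp[[\pi]]$ contained in $R\otimes_EV_a$. Any basis of it is a basis of $\Bt\otimes_{\Qp}V_a$ over $E\otimes_{\Qp}\Bt$.
\item $G_{\Qp}$ acts trivially on $\NN(V_a)/\pi\NN(V_a)$.
\item $\NN(V_a)$ has a basis $n_1,n_2$ with $\vp(n_1)=\Phi_1(\pi)n_2$ and $\vp(n_2)=-n_1+an_2$.
\end{enumerate}

Choose a basis $e_1,e_2$ of $V_a$, and write $n_2=y_1e_1+y_2e_2$ with $y_l\in R$.

\begin{definition}
We put
\[W=\begin{pmatrix}y_1&y_2\\ \vp(y_1)&\vp(y_2)\end{pmatrix},\qquad\tau=\big(\iota_0(y_1),\iota_0(y_2)\big),\]
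and call $\tau\in\Cp^2=\Cp\otimes_EV_a$ the \emph{period vector} of $V_a$.
\end{definition}

By (3), the elements $n_2,\vp(n_2)$ form a basis of $\NN(V_a)$. By (1), $\det W$ is therefore a unit of $E\otimes\Bt$, so it is nonzero in every $R_c$. The map $\iota_0$ is $G_E$-equivariant and kills $\pi$. Hence (2) gives
\begin{equation}\label{galois}
g(\tau)=\rho(g)^{-1}\tau\qquad(g\in G_E),
\end{equation}
where on the left $g$ acts on the coordinates, and $\rho(g)$ is its $\Cp$-linear action on $\Cp\otimes_EV_a$.

\begin{definition}
Let $A_n,B_n\in\OO[X]$, for $n\geq0$, be the solutions of the recurrence
\begin{equation}\label{rec}
u_{n+1}=au_n-\Phi_nu_{n-1}\qquad(n\geq1)
\end{equation}
with $(A_0,A_1)=(1,0)$ and $(B_0,B_1)=(0,1)$.
\end{definition}

\begin{lemma}\label{formula}
If $\xi(\gamma)=\varepsilon^{(n)}$, then
$\tau=\big(A_n(\xi),B_n(\xi)\big)\,\iota_n(W)$.
Moreover, $\tau\neq0$.
\end{lemma}

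\begin{proof}
By (3), we have $\vp^2(n_2)=a\vp(n_2)-\Phi_1(\pi)n_2$. As $\vp^{n-1}(\Phi_1(\pi))=\Phi_n(\pi)$, the sequence $\vp^n(y_l)$ satisfies \eqref{rec} with $X=\pi$. Thus
\[\vp^n(y_l)=A_n(\pi)y_l+B_n(\pi)\vp(y_l),\]
and applying $\iota_n$ gives the formula. By induction,
$A_{n-1}B_n-A_nB_{n-1}=\Phi_1\cdots\Phi_{n-1}$.
This product does not vanish at $\xi$, so $(A_n(\xi),B_n(\xi))\neq0$. By Lemma~\ref{limit}, $\iota_n(W)$ is invertible for large $n$. Hence $\tau\neq0$.
\end{proof}

\subsection{Independence of the periods}\label{indep}

Let $a^{(0)}=0$, and let $a^{(1)},\dots,a^{(s)}\in\varpi\OO$ be nonzero elements with distinct squares. We use the superscript $(j)$ for the objects attached to $a^{(j)}$ above. Let $\bG$ be the Zariski closure over $\Cp$ of the image of $G_{\Qp}$ in $\prod_{j=0}^s\GL(V^{(j)})$. The next lemma is an instance of the Goursat argument of Ribet \cite{Rib}.

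\begin{lemma}\label{monodromy}
The Zariski closure of the image of $I_E$ contains $\{1\}\times\prod_{j=1}^s\SL(V^{(j)})$.
\end{lemma}

\begin{proof}
The group $\bG$ is reductive, since it has a faithful semisimple representation. Let $\mathbf S$ be the derived group of $\bG^\circ$. The closure of the image of $G_E$ contains $\bG^\circ$, and $G_E/I_E$ is abelian. So the closure of the image of $I_E$ contains $\mathbf S$, and it suffices to determine $\mathbf S$.

Let $\delta$ be the unramified quadratic character of $G_{\Qp}$. Twisting by $\delta$ changes the sign of $\vp$ on $\Dcris$. For $a=0$, the map $(\nu_1,\nu_2)\mapsto(\nu_1,-\nu_2)$ shows that $V^{(0)}\cong V^{(0)}\otimes\delta$. Hence $\ker\delta$ has abelian image on $V^{(0)}$, and $\mathbf S$ acts trivially there.

Let $j\geq1$, and suppose that the image $\bG_j$ of $\bG$ in $\GL(V^{(j)})$ does not contain $\SL_2$. Then $\bG_j^\circ$ is a torus. It is not central, because $\ad V^{(j)}$ has nonzero Hodge--Tate weights. By irreducibility, $\bG_j$ permutes the two eigenlines of this torus transitively. So $V^{(j)}$ is isomorphic to its twist by a nontrivial quadratic character. That character occurs in $\ad V^{(j)}$, so it is crystalline and must equal $\delta$. Taking traces of $\vp$ gives $a^{(j)}=-a^{(j)}$, a contradiction.

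Thus the semisimple Lie algebra of $\mathbf S$ surjects $\bG$-equivariantly onto $\mathfrak{sl}(V^{(j)})$ for each $j\geq1$. If the surjections for $j$ and $j'$ have the same kernel, then $\ad^0V^{(j)}\cong\ad^0V^{(j')}$. The trace of $\vp$ on $\Dcris(\ad^0V_a)$ is $a^2/p-1$, so $j=j'$. The kernels are therefore distinct maximal ideals, and the Lie algebra surjects onto the direct sum.
\end{proof}

\begin{proposition}\label{periods}
After possibly interchanging the basis vectors of $V^{(0)}$, the $2s+1$ numbers
\[\tau^{(0)}_1,\qquad\tau^{(j)}_1,\ \tau^{(j)}_2\quad(1\le j\le s)\]
are algebraically independent over $\Eb$.
\end{proposition}

\begin{proof}
Suppose that both coordinates of $\tau^{(0)}$ are algebraic over $\Eb$. They are then fixed by an open subgroup of $I_E$. As $\tau^{(0)}\neq0$, equation \eqref{galois} shows that this subgroup fixes a nonzero vector of $V^{(0)}$. The vectors fixed by some open subgroup of inertia form a subrepresentation, which must be all of $V^{(0)}$. This is impossible, since one Hodge--Tate weight is nonzero. So we may assume that $\tau^{(0)}_1$ is transcendental over $\Eb$.

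Let $Q$ be a polynomial over $\Eb$ which vanishes at the given numbers, and view it as a function on $\bigoplus_j\Cp\otimes_EV^{(j)}$. Its coefficients are fixed by $I_E$. By \eqref{galois}, it vanishes on the orbit of $(\tau^{(j)})_j$ under the image of $I_E$, and hence on the orbit under the Zariski closure of that image. By Lemmas~\ref{formula} and~\ref{monodromy}, this orbit contains $\{\tau^{(0)}\}\times(\Cp^2\smallsetminus\{0\})^s$. So $Q$ becomes the zero polynomial when $\tau_1^{(0)}$ is substituted for its first variable. It follows that $Q=0$.
\end{proof}

\section{The local independence theorem}

We keep the notation of \S\ref{indep}. For $a=0$, we have $A_n=0$ when $n$ is odd and $B_n=0$ when $n$ is even. Let $C_n=A_n^{(0)}+B_n^{(0)}$ be the one which does not vanish. For $\xi$ of level $n$, put
\[\bt(\xi)=\big(C_n(\xi),\,A_n^{(1)}(\xi),B_n^{(1)}(\xi),\dots,A_n^{(s)}(\xi),B_n^{(s)}(\xi)\big)\in\OO_{\Cp}^{2s+1}.\]
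Let $Y=(Y_0,Y_{1,1},Y_{1,2},\dots,Y_{s,1},Y_{s,2})$ be the corresponding variables. For $Q\in\Lambda_E[Y]$, let $\mu(Q)$ be the least valuation of a coefficient of $Q$ as a series in $X$ and $Y$.

\begin{theorem}\label{local}
Let $\mathcal V$ be a finite-dimensional $E$-subspace of $\Lambda_E[Y]$. There is a constant $M$ such that
\[v\big(Q(\xi;\bt(\xi))\big)\le\mu(Q)+M\]
for all nonzero $Q\in\mathcal V$ and all $\xi$ of level at least $M$. In particular, these values are nonzero.
\end{theorem}

\begin{proof}
Suppose not. Then there are $Q_k\in\mathcal V$ with $\mu(Q_k)=0$, and characters $\xi_k$ of levels $n_k\to\infty$, such that $Q_k(\xi_k;\bt(\xi_k))\to0$. The unit sphere of $\mathcal V$ is compact, so we may assume that $Q_k\to Q$ with $Q\neq0$. Since the $\bt(\xi_k)$ are integral,
\begin{equation}\label{tozero}
Q(\xi_k;\bt(\xi_k))\longrightarrow0.
\end{equation}

Conjugating $\xi_k$ by an element of $G_E$ does not change the valuation in \eqref{tozero}, and $G_E$ has finitely many orbits on the generators of $\Zp(1)$. Passing to a subsequence, we may therefore assume that $\xi_k(\gamma)=\varepsilon^{(n_k)}$ for a single generator $\varepsilon$, which we use to define the periods. We may also assume that $n_k$ converges in $\hat\ZZ$, that $n_k\equiv c\bmod h$, and that $n_k\equiv e\bmod2$ with $e\in\{0,1\}$.

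Put $y=\vp^e(y_1^{(0)})$. For $(n,\xi)=(n_k,\xi_k)$ with $k$ large, Lemma~\ref{formula} gives
\begin{equation}\label{subst}
C_n(\xi)\,\iota_n(y)=\tau_1^{(0)},\qquad
\big(A_n^{(j)}(\xi),B_n^{(j)}(\xi)\big)=\tau^{(j)}\,\iota_n(W^{(j)})^{-1}.
\end{equation}
As $\tau_1^{(0)}\neq0$, the element $y$ is nonzero in $R_c$. So is $d=y\prod_{j\geq1}\det W^{(j)}$. Define
\[Q'=d^{\deg Q}\,Q\Big(\pi;\ y^{-1}Y_0,\ (Y_{1,1},Y_{1,2})(W^{(1)})^{-1},\dots,(Y_{s,1},Y_{s,2})(W^{(s)})^{-1}\Big)\in R_c[Y].\]
This polynomial is nonzero, because $\Lambda_E$ embeds in the domain $R_c$ and the change of variables is invertible over its fraction field.

Write $Q'=\sum_{\mathbf i}b_{\mathbf i}Y^{\mathbf i}$, and let $\boldsymbol\tau$ be the tuple of periods in Proposition~\ref{periods}. By \eqref{subst},
\[\sum_{\mathbf i}\boldsymbol\tau^{\mathbf i}\,\iota_{n_k}(b_{\mathbf i})=\iota_{n_k}(d)^{\deg Q}\,Q(\xi_k;\bt(\xi_k)).\]
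The right-hand side tends to $0$ by \eqref{tozero}. But the monomials $\boldsymbol\tau^{\mathbf i}$ are linearly independent over $\Eb$, so this contradicts Proposition~\ref{disjoint}.
\end{proof}

\section{Twisted \texorpdfstring{$L$}{L}-values}

\subsection{Mazur--Tate elements}

Let $f$ be a newform of weight two, level prime to $p$ and character $\psi$. For $x\in\QQ$, put
\[[x]^\pm=\frac{2\pi i}{2\Omega_f^\pm}\left(\int_{i\infty}^xf(z)\,dz\pm\int_{i\infty}^{-x}f(z)\,dz\right).\]
The periods $\Omega_f^\pm\in\CC^\times$ can be chosen so that all these numbers are integers of the coefficient field of $f$ \cite{MTT,Shi}. For a primitive character $\chi$ of conductor $p^{n+1}$, with sign $\pm$ and Gauss sum $G(\chi)$, we have
\begin{equation}\label{birch}
\Lalg(f,\chi):=\frac{G(\chi)L(f,\bar\chi,1)}{\Omega_f^\pm}=\sum_{x\bmod p^{n+1}}\chi(x)\,[x/p^{n+1}]^\pm.
\end{equation}

Fix a character $\eta$ modulo $p$, possibly trivial, of sign $\pm$. The Mazur--Tate elements \cite{MT} are
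\[\Theta_n=\sum_{x\in(\ZZ/p^{n+1}\ZZ)^\times}\eta(x)\,[x/p^{n+1}]^\pm\,(1+X)^{\ell(x)}\in\Lambda/\omega_n\qquad(n\geq0).\]
If $\xi$ has level $n$, then $\Theta_n(\xi)=\Lalg(f,\eta\xi)$. By Rohrlich's theorem \cite{Roh}, this is nonzero for all but finitely many $\xi$. The Hecke relation $a_p[x]^\pm=\sum_{b=0}^{p-1}[(x+b)/p]^\pm+\psi(p)[px]^\pm$ gives
\begin{equation}\label{threeterm}
\Theta_{n+1}\equiv a_p\Theta_n-\psi(p)\Phi_n\Theta_{n-1}\pmod{\omega_n}\qquad(n\geq1).
\end{equation}

Let $\alpha$ be a root of the Hecke polynomial at $p$ with $v(\alpha)<1$. The $\eta$-component $L_{p,\alpha}(f,\eta)$ of the $p$-adic $L$-function of \cite[Chapter I]{MTT} is a power series converging on the open unit disc, and for $\xi$ of level $n$ it satisfies
\begin{equation}\label{interp}
L_{p,\alpha}(f,\eta)(\xi)=\alpha^{-n-1}\Lalg(f,\eta\xi).
\end{equation}

\subsection{Supersingular forms}

Suppose that $v(a_p)>0$. Choose a root of unity $\kappa$ with $\kappa^2=\psi(p)$, and let $A_n,B_n$ be the polynomials attached to $a=a_p/\kappa$. The following is Sprung's decomposition \cite{Spr}. We include a proof in the form that we need.

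\begin{proposition}\label{ss}
There exist $L_1,L_2\in\Lambda$ such that, for all $n\geq1$ and all $\xi$ of level $n$,
\[\Lalg(f,\eta\xi)=\kappa^n\big(L_1(\xi)A_n(\xi)+L_2(\xi)B_n(\xi)\big).\]
At least one of $L_1,L_2$ is nonzero, and both are nonzero if $a_p=0$.
\end{proposition}

\begin{proof}
Let $k\geq1$, and let $u_{k+1},u_k\in\Lambda$ be lifts of $\Theta_{k+1},\Theta_k$. By \eqref{threeterm} and the equality $\omega_k=\Phi_k\omega_{k-1}$, we have
\begin{equation}\label{exact}
a_pu_k-u_{k+1}=\psi(p)\Phi_ku_{k-1}
\end{equation}
for some lift $u_{k-1}\in\Lambda$ of $\Theta_{k-1}$. By descending induction, for every $n$ there are lifts $u_0,\dots,u_n$ satisfying \eqref{exact} for $1\le k<n$. The pairs $(u_0,u_1)$ which arise in this way form a decreasing sequence of nonempty closed subsets of the compact space $\Lambda^2$. So there is an infinite sequence of lifts satisfying \eqref{exact}.

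The sequence $\kappa^{-n}u_n$ satisfies \eqref{rec}, which gives the formula with $L_1=u_0$ and $L_2=\kappa^{-1}u_1$. The non-vanishing follows from Rohrlich's theorem, applied to even and odd $n$ separately when $a_p=0$.
\end{proof}

\subsection{Ordinary forms}

Suppose that $v(a_p)=0$, and let $\alpha$ be the unit root. Then $L_1=\alpha L_{p,\alpha}(f,\eta)$ lies in $\Lambda$, and \eqref{interp} reads
\begin{equation}\label{ord}
\Lalg(f,\eta\xi)=\alpha^nL_1(\xi).
\end{equation}
Again $L_1\neq0$ by Rohrlich's theorem. To handle the factors $\alpha^n$, we use the classical Skolem--Mahler--Lech theorem in the following form.

\begin{lemma}\label{sml}
Let $g_1,\dots,g_t\in E^\times$ be multiplicatively independent. Let $(Q_{\mathbf e})_{\mathbf e\in\ZZ^t}$ be a finitely supported family, not identically zero, in an $E$-vector space. Then $\sum_{\mathbf e}g^{k\mathbf e}Q_{\mathbf e}\neq0$ for all but finitely many integers $k\geq0$.
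\end{lemma}

\begin{proof}
Apply a linear form which does not kill all the $Q_{\mathbf e}$. We obtain a nonzero linear recurrence sequence in characteristic zero, in which no ratio of two distinct characteristic roots is a root of unity. By \cite{Lec}, such a sequence has finitely many zeros.
\end{proof}

\section{Algebraic relations}

\subsection{The varieties \texorpdfstring{$Z_c$}{Zc}}

Let $(f_i,\eta_i)$, for $1\le i\le r$, be as in the introduction. It is convenient to allow a scaling factor $\lambda\in E^\times$, and to put
\[\bx(\xi)=\big(\lambda^n\Lalg(f_i,\eta_i\xi)\big)_{1\le i\le r}\qquad\text{for $\xi$ of level $n$}.\]
Theorem~\ref{introA} is the case $\lambda=1$.

Let $J_{\mathrm{ord}}$ be the set of $i$ with $f_i$ ordinary, and $J_0$ the set of $i$ with $a_p(f_i)=0$. Divide the remaining indices into classes $J_1,\dots,J_s$ according to the value of $a_p(f_i)^2/\psi_i(p)$. Choose the signs of the square roots $\kappa_i$ of $\psi_i(p)$ so that $a_p(f_i)/\kappa_i$ takes a single value $a^{(j)}$ on $J_j$. These values satisfy the hypotheses of \S\ref{indep}. We write $L_{i,1},L_{i,2}$ for the series attached to $(f_i,\eta_i)$ in the previous section.

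Let $m$ be the least common multiple of $2$, the orders of the $\kappa_i$, and the order of the torsion subgroup of the group generated by the $\lambda\alpha_i$ with $i\in J_{\mathrm{ord}}$. The $m$-th powers of these $\lambda\alpha_i$ generate a free abelian group. Choose a basis $g_1,\dots,g_t$ of it, and write $(\lambda\alpha_i)^m=g^{\mathbf e_i}$.

\begin{definition}
For $0\le c<m$, define a morphism $\Psi_c:\mathbb G_m^t\times\mathbb A^{2s+1}\to\mathbb A^r$ over $\Lambda_E$ by
\[\Psi_c(U,Y)_i=\begin{cases}
(\lambda\alpha_i)^cL_{i,1}\,U^{\mathbf e_i}&\text{if }i\in J_{\mathrm{ord}},\\
\kappa_i^cL_{i,1}\,Y_0&\text{if $i\in J_0$ and $c$ is even},\\
\kappa_i^cL_{i,2}\,Y_0&\text{if $i\in J_0$ and $c$ is odd},\\
\kappa_i^c(L_{i,1}Y_{j,1}+L_{i,2}Y_{j,2})&\text{if $i\in J_j$ with $j\geq1$}.
\end{cases}\]
Let $Z_c\subset\mathbb A^r_K$ be the Zariski closure of its image over $K$.
\end{definition}

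The variety $Z_c$ is irreducible. By the non-vanishing statements of the previous section, it is a product of the kind described in Theorem~\ref{introA}.

\begin{theorem}\label{main}
Let $P\in\Lambda_E[T_1,\dots,T_r]$, and let $\xi$ run over the characters of level $n\equiv c\bmod m$. If $P$ vanishes on $Z_c$, then $P(\xi;\bx(\xi))=0$ for all such $\xi$. Otherwise this equation holds for only finitely many of them.
\end{theorem}

\begin{proof}
Write $P\circ\Psi_c=\sum_{\mathbf e}U^{\mathbf e}Q_{\mathbf e}(Y)$ with $Q_{\mathbf e}\in\Lambda_E[Y]$. Then $P$ vanishes on $Z_c$ if and only if all the $Q_{\mathbf e}$ are zero. For $n=c+mk$, put
\[Q^{[n]}(Y)=\sum_{\mathbf e}g^{k\mathbf e}\,Q_{\mathbf e}(\lambda^nY).\]
By Proposition~\ref{ss} and \eqref{ord}, every $\xi$ of level $n$ satisfies
\[P(\xi;\bx(\xi))=Q^{[n]}(\xi;\bt(\xi)).\]
This proves the first assertion.

Suppose that some $Q_{\mathbf e}$ is nonzero. By Lemma~\ref{sml}, $Q^{[n]}\neq0$ for all large $n\equiv c\bmod m$. Each $Q_{\mathbf e}$ is a finite sum of terms $F\,Y^{\mathbf i}$ with $F\in\Lambda_E$, and all the $Q^{[n]}$ lie in the $E$-span $\mathcal V$ of these finitely many terms. Theorem~\ref{local}, applied to $\mathcal V$, shows that $Q^{[n]}(\xi;\bt(\xi))\neq0$ once $n$ is large. There are only finitely many characters of each level, so the theorem follows.
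\end{proof}

\begin{remark}\label{bounded}
If all the $f_i$ are supersingular and $\lambda=1$, then $Q^{[n]}$ does not depend on $n$. When $P$ does not vanish on $Z_c$, Theorem~\ref{local} then shows that $v(P(\xi;\bx(\xi)))$ is bounded for large $n\equiv c\bmod m$. So the relation fails even modulo a fixed power of $p$.
\end{remark}

\begin{corollary}\label{dense}
Suppose that the $\lambda\alpha_i$ with $i\in J_{\mathrm{ord}}$ are multiplicatively independent, and that (B) holds. Then every $\Psi_c$ is dominant. For each nonzero $P\in\Lambda_E[T_1,\dots,T_r]$, we have $P(\xi;\bx(\xi))\neq0$ for all but finitely many $\xi$.
\end{corollary}

\begin{proof}
The vectors $\mathbf e_i$ are linearly independent, and $L_{i,1}\neq0$ for $i\in J_{\mathrm{ord}}$. Each of $J_0,\dots,J_s$ has at most one element, so the other coordinates of $\Psi_c$ are linear forms in disjoint sets of variables. They are nonzero by Proposition~\ref{ss}. Hence $Z_c=\mathbb A^r_K$ for every $c$, and Theorem~\ref{main} applies.
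\end{proof}

\subsection{Complex \texorpdfstring{$L$}{L}-values}

To pass from the algebraic parts to the $L$-values themselves, we must eliminate the Gauss sum. We do this with the functional equation.

\begin{theorem}\label{complex}
Suppose that (A) and (B) hold, and let $0\neq P\in\CC[T_1,\dots,T_r]$. Then $P$ vanishes at $(L(f_i,\chi,1))_{1\le i\le r}$ for only finitely many primitive $\chi$ of $p$-power conductor.
\end{theorem}

\begin{proof}
Suppose that $P$ vanishes at $(L(f_i,\bar\chi,1))_i$ for all $\chi$ in an infinite set. Passing to an infinite subset, we may assume that $\chi=\eta\xi$ with $\eta$ fixed, and that each $\psi_i(p)^n$ is constant, where $n$ is the level of $\xi$. The numbers $l_i=L(f_i,\bar\chi,1)/\Omega_{f_i}^\pm$ are algebraic. Absorb the periods into $P$, and expand its coefficients in a basis of $\CC$ over $\Qbar$. This gives a nonzero polynomial over $\Qbar$ vanishing at all the points $(l_i)_i$. After shrinking the set again, we may replace it by an irreducible factor, which we still call $P$.

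Take $\lambda=p^{-1/2}$ and $\eta_i=\eta$. Since $(\lambda\alpha_i)^2=\psi_i(p)\alpha_i/\beta_i$, the hypotheses of Corollary~\ref{dense} hold. The coordinates of $\bx(\xi)$ are
\[x_i=zl_i,\qquad\text{where}\quad z=p^{-n/2}G(\chi),\quad z\bar z=p.\]
If $P$ is homogeneous, then $P(\bx(\xi))=0$ infinitely often, which contradicts the corollary. So suppose that $P$ is not homogeneous.

Put $q=p^{n+1}$. The functional equation \cite[Proposition 14.20]{IK} is
\[L(f_i,\bar\chi,1)=w_i\,\psi_i(q)\,\bar\chi(N_i)\,\frac{G(\bar\chi)^2}{q}\,\overline{L(f_i,\bar\chi,1)},\]
where $w_i\neq0$ depends only on $f_i$. Multiplying by $G(\chi)$, we find that $\bar x_i=c_i\,\xi(N_i)\,x_i$, with $c_i\neq0$ constant on our set. The constant $c_i$ is algebraic, since $x_i$ is algebraic and almost always nonzero. Enlarge $E$ to contain the $c_i$ and the coefficients of $P$ and of its complex conjugate $\bar P$. Put
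\[D_i=p^{-1}c_i(1+X)^{\ell(N_i)}\in\Lambda_E^\times,\qquad\text{so that}\quad\bar l_i=z\,D_i(\xi)\,x_i.\]
With a new variable $S$, consider the polynomials
\[F=S^{\deg P}P(T_1/S,\dots,T_r/S),\qquad F^*=\bar P(SD_1T_1,\dots,SD_rT_r).\]
Both have positive degree in $S$, and both vanish when evaluated at $\xi$, $T=\bx(\xi)$ and $S=z$.

The polynomial $F$ is the homogenization of an absolutely irreducible polynomial, so it is irreducible over $K$. Give each $T_i$ degree $1$ and give $S$ degree $-1$. Then $F^*$ is homogeneous for this grading, and hence so are all its factors. But $F$ is not, because $P$ is not homogeneous. Thus $F$ and $F^*$ are coprime. Their resultant with respect to $S$ is a nonzero element of $\Lambda_E[T_1,\dots,T_r]$ which vanishes at $(\xi;\bx(\xi))$ for infinitely many $\xi$. This contradicts Corollary~\ref{dense}.
\end{proof}

\begin{corollary}\label{curves}
The conclusion of Theorem~\ref{complex} holds for the newforms attached to elliptic curves over $\QQ$ with good reduction at $p$ whose reductions are pairwise non-isogenous over $\Fbar$.
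\end{corollary}

\begin{proof}
All supersingular elliptic curves over $\Fbar$ are isogenous, so at most one occurs and (B) holds. The ordinary reductions have distinct imaginary quadratic fields $\QQ(\alpha_i)$. The class of $\alpha_i/\beta_i$ in $\Qbar^\times\otimes\QQ$ is nonzero, as its valuation is $-1$. The absolute Galois group of $\QQ$ acts on this class through the quadratic character of $\QQ(\alpha_i)$. Eigenvectors for distinct characters are linearly independent, which gives (A).
\end{proof}

\subsection{Supersingular \texorpdfstring{$p$-adic $L$}{p-adic L}-functions}

\begin{theorem}\label{padic}
Suppose that all the $f_i$ are supersingular at $p$.
\begin{itemize}
\item[(i)] If (B) holds, then for any choice of the roots $\alpha_i$, the functions $L_{p,\alpha_i}(f_i,\eta_i)$ are algebraically independent over $K$.
\item[(ii)] If the ratios $\alpha_i/\beta_i$ are multiplicatively independent, then the $2r$ functions $L_{p,\alpha_i}(f_i,\eta_i)$, $L_{p,\beta_i}(f_i,\eta_i)$ are algebraically independent over $K$.
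\end{itemize}
\end{theorem}

\begin{proof}
The hypothesis of (ii) implies (B), because $a_p(f_i)^2/\psi_i(p)=p(\alpha_i/\beta_i+2+\beta_i/\alpha_i)$. Take $\lambda=1$. Let
\[P=\sum P_{\mathbf e,\mathbf e'}\,T^{\mathbf e}\,T'^{\mathbf e'}\in\Lambda_E[T_1,\dots,T_r,T_1',\dots,T_r']\]
be a nonzero relation between the $2r$ functions, which in case (i) does not involve $T'$. Put
\[P_n(T)=P\big((\alpha_i^{-n-1}T_i)_i,(\beta_i^{-n-1}T_i)_i\big).\]
By \eqref{interp}, we have $P_n(\xi;\bx(\xi))=0$ for every $\xi$ of level $n$.

In case (i), $P_n\neq0$ for all $n$. In case (ii), the coefficient of $T^{\mathbf d}$ in $P_n$ is
\[\beta^{-(n+1)\mathbf d}\sum_{\mathbf e}(\beta/\alpha)^{(n+1)\mathbf e}P_{\mathbf e,\mathbf d-\mathbf e},\]
so $P_n\neq0$ for large $n$ by Lemma~\ref{sml}. By Corollary~\ref{dense}, $\Psi_0$ is dominant, so $P_n\circ\Psi_0\neq0$ for large $n$. These polynomials lie in a fixed finite-dimensional $E$-subspace of $\Lambda_E[Y]$. When $m\mid n$, they vanish at $(\xi;\bt(\xi))$ for every $\xi$ of level $n$. This contradicts Theorem~\ref{local}.
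\end{proof}

\section{Relations to existing work}

\subsection{Valuations of a single form}

For $r=1$ and $P=T_1$, Remark~\ref{bounded} says that the twisted values of a supersingular form have bounded valuation. This case is known, with exact formulae, from \cite{PR,Kur,Pol,Spr}. Lemma~\ref{formula} explains the limiting constants in those formulae through Hodge--Tate periods. For example, if $a_p=0$, then $C_n=\pm\Phi_{n-1}\Phi_{n-3}\cdots$ is, up to a constant, a truncation of one of Pollack's half-logarithms. Its valuation at a character of level $n$ tends to $p/(p^2-1)$.

The principle that the Hodge--Tate structure governs local conditions high in a ramified tower goes back to the work on universal norms of Coates and Greenberg \cite{CG}; see also \cite{Ber05}. Theorem~\ref{local} may be viewed as a non-linear statement of this kind for several representations at once.

\subsection{Forms of the same local type}

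Some hypothesis such as (B) is necessary in Corollary~\ref{dense}. The factor of $Z_c$ attached to a class $J_j$ has dimension at most two, and the factor attached to $J_0$ has dimension at most one. So the twisted values of any three supersingular forms with the same $a_p^2/\psi(p)$, or of any two forms with $a_p=0$, satisfy a nontrivial linear relation over $\Lambda_E$ on each progression of layers. These relations are consequences of the decompositions in \cite{Pol,Spr,LLZ}. Theorem~\ref{main} shows that, for supersingular forms of weight two, every relation which holds infinitely often on such a progression follows from the linear relations supplied by those decompositions.

\end{document}
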